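\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks,hypertexnames=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\renewcommand*{\thesection}{\ifnum\value{part}>0 \thepart.\fi\arabic{section}}
\newcommand{\paperpart}[1]{\refstepcounter{part}\setcounter{section}{0}\section*{Part \thepart.\ #1}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
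\newcommand{\eps}{\varepsilon}

\title{Furstenberg's theorem for volume-preserving\\ diffeomorphisms with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a nonlinear form of Furstenberg's theorem on random products that holds in every dimension and allows finitely supported noise. Compose independent random volume-preserving diffeomorphisms of a closed manifold, and assume a spectral gap on $L^2$. The top Lyapunov exponent is positive unless the diffeomorphisms preserve a smooth Riemannian metric, or a finite family of smooth foliations on an open set of full volume. When the exponent vanishes, all invariant measurable geometric structures are smooth on one such open set. In particular, for a volume-preserving action of any group with a spectral gap, an invariant measurable Riemannian metric is smooth everywhere. The gap forces the rescaled graphs of an invariant structure to converge in measure along subsequences, and the limits are linear. This gives affine approximations near most points. Random words of small distortion carry them to every point of an open set.
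\end{abstract}

\section{The smooth alternative}\label{sec:statement}
Let $M$ be a closed connected $C^\infty$ manifold of dimension $d\ge2$, and let $m$ be a probability on $M$ with smooth positive density. Let $\mu$ be a compactly supported probability on the group of $C^\infty$ diffeomorphisms preserving $m$. The case of main interest is that of finite support. Write $\Gamma$ for the group generated by the support of $\mu$. For independent $\gamma_1,\gamma_2,\ldots$ of law $\mu$ put $g_n=\gamma_n\cdots\gamma_1$ and
\[
 \lambda(\mu)=\lim_{n\to\infty}\frac1n\,\EE\int_M\log\|D_xg_n\|\,dm(x)\ \ge0 .
\]
We say that $\mu$ has a \emph{spectral gap} if there is $C_0$ such that every bounded measurable $\varphi$ satisfies
\begin{equation}\label{gap}
 \iint|\varphi(x)-\varphi(y)|^2\,dm(x)\,dm(y)\le C_0\iint|\varphi(\gamma x)-\varphi(x)|^2\,d\mu(\gamma)\,dm(x).
\end{equation}
A countable group of diffeomorphisms preserving $m$ has no almost invariant vectors in $L^2_0(m)$ exactly when it carries a finitely supported $\mu$ with this property.

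An \emph{invariant web} consists of a $\Gamma$-invariant open set $O\subset M$ of full measure, a finite covering $\widetilde O\to O$ with a lift of the action, and a $\Gamma$-invariant smooth foliation of $\widetilde O$ whose leaves have dimension strictly between $0$ and $d$. Locally on $O$ this is a finite family of foliations.

\begin{theorem}\label{main}
Suppose that $\mu$ has a spectral gap. If $\Gamma$ preserves no smooth Riemannian metric on $M$ and has no invariant web, then $\lambda(\mu)>0$.
\end{theorem}

The theorem comes from a regularity statement. Let $G_k$ be the Lie group of $k$-jets at $0$ of local diffeomorphisms of $(\R^d,0)$, and let $Z$ be a manifold with a smooth $G_k$-action. A \emph{structure of type $Z$} is a measurable section of the bundle with fiber $Z$ associated to the bundle of $k$-jets of charts of $M$. Tensor fields, subbundles of $TM$, conformal structures and connections are examples. A structure is \emph{invariant} if each $\gamma\in\Gamma$ preserves it almost everywhere.

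\begin{theorem}\label{regularity}
Suppose that $\mu$ has a spectral gap and $\lambda(\mu)=0$. There is a $\Gamma$-invariant open set $O$ with $m(O)=1$ and the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every invariant structure agrees almost everywhere on $O$ with a $C^\infty$ structure.
\item The action lifts to a finite covering $\widetilde O\to O$ on which it preserves a flag of smooth subbundles $0=E_0\subsetneq E_1\subsetneq\cdots\subsetneq E_l=T\widetilde O$ and a smooth conformal structure on each $E_i/E_{i-1}$.
\end{enumerate}
Conversely, if $\mu$ is symmetric, property \textup{(2)} implies $\lambda(\mu)=0$.
\end{theorem}

\begin{theorem}\label{metric}
Suppose that $\mu$ has a spectral gap. Every invariant measurable Riemannian metric agrees almost everywhere with a $C^\infty$ metric on all of $M$. If such a metric exists, then $\Gamma$ is dense in a compact Lie group acting smoothly and transitively on $M$.
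\end{theorem}

\begin{corollary}\label{spheres}
Let $M=S^d$ with $d$ even. If $\mu$ has a spectral gap and all $\Gamma$-orbits are dense, then $\lambda(\mu)>0$ or $\Gamma$ is smoothly conjugate to a subgroup of $\mathrm O(d+1)$.
\end{corollary}

Theorem~\ref{metric} is false without the gap: Gunesch and Katok~\cite{GK} constructed weakly mixing volume-preserving diffeomorphisms with an invariant measurable metric. The web cannot be omitted from Theorem~\ref{main}. Take finitely many left translations of $\mathrm{SU}(2)$ with a spectral gap~\cite{Drinfeld}, and add one diffeomorphism $f$ that rotates the Hopf circles $x\,\mathrm U(1)$ by a smooth nonconstant angle depending on the circle. The uniform measure on these maps has a gap. Its exponent is zero, because the maps are isometric on the circles and on the quotient $S^2$. No smooth metric is invariant, because $\|Df^n\|$ is unbounded. We do not classify the actions with a web, and we do not know whether one can always take $O=M$ in Theorem~\ref{regularity}.

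\paragraph{Introduction.}
Furstenberg~\cite{Furstenberg} proved that a random product of unimodular matrices has a positive exponent unless the matrices preserve an inner product or a finite family of proper subspaces. For diffeomorphisms, the work of Ledrappier~\cite{Ledrappier}, Carverhill~\cite{Carverhill} and Baxendale~\cite{Baxendale} gives the same alternative in each tangent space, with measurable dependence on the point. A measurable metric or plane field says little about the diffeomorphisms, and it is hard to exclude one. The problem is to replace these obstructions by smooth ones. See \cite[\S9]{Wilkinson} for the general question of describing conservative systems with zero exponents, and \cite[Problem~6.5]{Filip} for the related problem of criteria for uniform expansion.

For stochastic flows satisfying a bracket condition, the noise itself provides the smoothness; see \cite{Baxendale,Carverhill} and the recent work of Liu, Liu and Zhang~\cite{LLZ}. A finitely supported measure has no smoothing effect. Dolgopyat and Krikorian~\cite{DK} used a KAM scheme to show that small perturbations of a tuple of rotations generating a dense subgroup of $\mathrm{SO}(d+1)$ are conjugate to rotations if their exponents vanish. DeWitt~\cite{DeWitt} extended this to isotropic manifolds. Our results involve no closeness to a model. In the opposite direction, DeWitt, Dolgopyat and Zhang~\cite{DD,DDZ} deduce a spectral gap from expansion on average. Over hyperbolic and partially hyperbolic maps, Kalinin and Sadovskaya~\cite{KS} proved continuity of invariant subbundles and conformal structures for cocycles with one exponent. They use holonomies along stable and unstable manifolds, which are absent here.

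The passage from a measurable to a smooth metric is also a basic problem in Zimmer's program. For groups with property~(T), Zimmer~\cite{ZimmerSpectrum} showed that a measurable invariant metric forces discrete spectrum. Brown, Fisher and Hurtado~\cite{BFH} obtained an invariant metric from strong property~(T) and uniform subexponential growth of derivatives. Lee and Miller~\cite{LM} recently proved that a smooth action of a group with property~(T) that preserves a probability and a measurable metric preserves a smooth metric. Their measure is arbitrary, and they apply property~(T) to a representation built from random local metrics. Theorem~\ref{metric} concerns volume only, but it needs a gap in the single representation $L^2_0(m)$ and nothing about the group. It applies, for example, to free groups.

Several steps have precedents. Lemma~\ref{orbit} is a form of the incompatibility of strong ergodicity with amenability~\cite{CFW,JS}. Lemma~\ref{compact} extends to amenable Lie groups a compactness principle known for compact targets from Schmidt~\cite{Schmidt} and Ioana and Tucker-Drob~\cite{ITD}. Moving the center of a blow-up, as in Lemma~\ref{blowup}, goes back to Preiss~\cite{Preiss}. For analytic actions of higher-rank lattices, Rodriguez Hertz and Wang~\cite{RHW} obtain a group law by comparing a measurable chart with the chart at a displaced center. They also prove completeness of invariant fields by applying ergodicity to the lifetime. We use this last argument, for a radius in place of a lifetime, in the proof of Theorem~\ref{metric}. The passage from approximation on balls to differentiability is a version in measure of Campanato's criterion~\cite{Campanato}.

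\paragraph{Outline of the proof.}
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \textbf{Compactness for amenable cocycles.}
If $\lambda(\mu)=0$, the jets of the action take values in an amenable Lie group in suitable measurable frames (Lemma~\ref{reduction}). For such a cocycle the gap has a strong consequence: every asymptotically equivariant sequence of maps into a compact space has a subsequence that converges in measure (Lemma~\ref{compact}).

\item \textbf{Approximation near most points.}
Rescale the graph of an invariant structure about the point over $x$, and regard the result as a measure. These measures are asymptotically equivariant, so a subsequence converges. Nearby centers have the same limit, which is therefore a subgroup, and in fact the graph of a linear map (Lemma~\ref{blowup}). One application gives constant approximations with error $o(r^\alpha)$, $\alpha<1$, on most of a typical ball of radius $r$. Further applications give affine approximations with error $o(r^{4/3})$ (Propositions~\ref{holder} and~\ref{affine}).

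\item \textbf{Approximation near every point of an open set.}
On some open set, every point has slow growth of derivatives with probability at least $1/2$ (Proposition~\ref{slow}). A ball of radius $\rho$ about such a point equidistributes in time $O(\log(1/\rho))$, with distortion at most $\rho^{-\eps}$. Some word thus carries it to a place where the approximation is good. Pulling back shows that the structure is $C^1$ (Proposition~\ref{C1}), and the argument repeats for its jets.
\end{enumerate}

\paperpart{Amenable cocycles and the spectral gap}
\noindent\textbf{Outline of Part I.}
Lemma~\ref{orbit} confines an equivariant map to one orbit. Applied to independent copies of a weak limit, it yields the compactness statement of Lemma~\ref{compact}. Lemma~\ref{reduction} brings the jets of the action into this setting. All manifolds and Lie groups are second countable.

\section{Equivariant maps}\label{sec:equivariant}
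In this section $(X,m)$ is any standard probability space with a measurable map $(\gamma,x)\mapsto\gamma x$ that carries $\mu\otimes m$ to $m$ and satisfies \eqref{gap}. The inequality extends to vector-valued functions. It implies \emph{ergodicity}: a measurable function with $\varphi(\gamma x)=\varphi(x)$ almost everywhere is constant. Let $H$ be an amenable Lie group acting continuously on a locally compact second countable Hausdorff space $Z$, and let $c(\gamma,x)\in H$ be measurable.

\begin{lemma}[One orbit]\label{orbit}
If $f:X\to Z$ is measurable and $f(\gamma x)=c(\gamma,x)f(x)$ almost everywhere, then $f$ takes almost all its values in one $H$-orbit.
\end{lemma}
\begin{proof}
By Reiter's condition there is a probability density $\theta$ on $H$ whose left translates satisfy
\[
 \iint\|\theta-c(\gamma,x)\theta\|_1\,d\mu\,dm\le 1/C_0 .
\]
Let $\theta_z$ be the image of $\theta$ under $h\mapsto h^{-1}z$. Then $\|\theta_{hz}-\theta_z\|\le\|\theta-h\theta\|_1$. For a finite Borel partition $\mathcal P$ of $Z$ consider the unit vector $\Phi(x)=\bigl(\theta_{f(x)}(S)^{1/2}\bigr)_{S\in\mathcal P}$. Since $(\sqrt a-\sqrt b)^2\le|a-b|$, we have $|\Phi(\gamma x)-\Phi(x)|^2\le\|\theta-c(\gamma,x)\theta\|_1$. So \eqref{gap} gives
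\[
 \iint\langle\Phi(x),\Phi(y)\rangle\,dm(x)\,dm(y)\ge1/2 .
\]
Let $\mathcal P$ run through a refining sequence that generates the Borel sets. If $f(x)$ and $f(y)$ lie in different orbits, then $\theta_{f(x)}$ and $\theta_{f(y)}$ are mutually singular, and $\langle\Phi(x),\Phi(y)\rangle\to0$. Hence a set of pairs of positive measure has both values in a common orbit. By Fubini's theorem the preimage of some orbit has positive measure, and by ergodicity it has full measure.
\end{proof}

\begin{lemma}[Compactness of asymptotically equivariant maps]\label{compact}
Suppose that $Z$ is a compact metric space. Let $f_j:X\to Z$ be measurable maps such that $\dist(f_j(\gamma x),c(\gamma,x)f_j(x))\to0$ in measure for $\mu\otimes m$. Then a subsequence of $(f_j)$ converges in measure.
\end{lemma}
\begin{proof}
\textbf{The limit extensions have a gap.}
Pass to a subsequence such that $b\circ f_j$ converges weak-$*$ in $L^\infty(X)$ for each $b\in C(Z)$. The limits are $x\mapsto\int b\,d\nu_x$ for a measurable family of probabilities $\nu_x$ on $Z$. Put
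\[
 m_n=\int\delta_x\otimes\nu_x^{\otimes n}\,dm(x),\qquad \gamma(x,z)=(\gamma x,c(\gamma,x)z)\quad(z\in Z^n).
\]
Call a bounded function $\varphi$ on $X\times Z^n$ a test function if it is measurable in $x$ and continuous in $z$. With $F=(f_{j_1},\ldots,f_{j_n})$ we have
\begin{equation}\label{iterated}
 \int\varphi\,dm_n=\lim_{j_1\to\infty}\cdots\lim_{j_n\to\infty}\int\varphi(x,F(x))\,dm(x).
\end{equation}
By hypothesis, $\varphi(\gamma x,F(\gamma x))-\varphi(\gamma x,c(\gamma,x)F(x))\to0$ in measure when all the indices tend to infinity. The $\mu$-averages of $\varphi\circ\gamma$ and $|\varphi\circ\gamma-\varphi|^2$ are again test functions. Apply \eqref{iterated} to the first of them. It shows that the map $(\gamma,x,z)\mapsto\gamma(x,z)$ carries $\mu\otimes m_n$ to $m_n$. Next apply \eqref{gap} to $x\mapsto\varphi(x,F(x))$ and pass to the limit. This gives \eqref{gap} for test functions on $(X\times Z^n,m_n)$. They are dense in $L^2(m_n)$, so \eqref{gap} holds there in general.

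\step{The fiber measures are point masses.}
By Lemma~\ref{orbit}, the projection of $m_n$ to $Z^n$ is carried by one orbit $Z_n$ of the diagonal action. The orbit $Z_{n+1}$ projects onto $Z_n$, and all these orbits have dimension at most $\dim H$. Choose $n$ with $\dim Z_{n+1}=\dim Z_n$. The fibers of $Z_{n+1}\to Z_n$ are then countable. For almost every $x$ the measure $\nu_x$ is carried by one of these fibers, so it has atoms. Thus the diagonal of $Z^2$ has positive $m_2$-measure, and it contains $Z_2$. It follows that $\nu_x=\delta_{f(x)}$ for a measurable map $f$. The test function $\dist(z,f(x))$ shows that $f_j\to f$ in measure.
\end{proof}

\section{The jets of the action}\label{sec:jets}
From now on $\mu$ has a spectral gap on $M$. Every point of $M$ has a chart in which $m$ is Lebesgue measure. Choose finitely many disjoint open sets of total measure one, each relatively compact in such a chart. Identify their union with a bounded open set $\Omega\subset\R^d$. When $x$ and $\gamma x$ lie in $\Omega$, let $J(\gamma,x)\in G_k$ be the $k$-jet of $h\mapsto\gamma(x+h)-\gamma x$. Its linear part $A(\gamma,x)$ has determinant $\pm1$. A structure of type $Z$ is now a measurable map $\sigma:\Omega\to Z$, and invariance reads
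\begin{equation}\label{invariance}
 \sigma(\gamma x)=J(\gamma,x)\sigma(x).
\end{equation}
By Lusin's theorem the diffeomorphisms preserving both $m$ and $\sigma$ form a closed group. It is therefore enough to have \eqref{invariance} for $\mu\otimes m$-almost every $(\gamma,x)$.

We use three classical facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For a compactly supported probability on the diffeomorphism group of a closed manifold, a stationary probability with all Lyapunov exponents zero is invariant under almost every map. This is the invariance principle; see \cite{Ledrappier,Crauel} and \cite[Theorem~B]{AV}.
\item\label{F2} The action of $\GL_d(\R)$ on the probabilities on the manifold of complete flags of $\R^d$ has locally closed orbits and amenable stabilizers; see \cite{Moore} and \cite[\S3.2]{ZimmerBook}.
\item\label{F3} A closed amenable subgroup of $\GL_d(\R)$ has a closed subgroup of finite index that preserves a flag of subspaces and a conformal structure on each successive quotient~\cite{Moore}.
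\end{enumerate}

\begin{lemma}[Amenable reduction]\label{reduction}
Suppose that $\lambda(\mu)=0$. There is an invariant structure of type $\GL_d(\R)/H$ for some closed amenable subgroup $H$. For every invariant structure $\sigma$ of type $Z$ there are $z_0\in Z$, a closed amenable subgroup $H_0<G_k$ fixing $z_0$, and a measurable map $e:\Omega\to G_k$ such that, almost everywhere,
\[
 \sigma(x)=e(x)z_0,\qquad e(\gamma x)^{-1}J(\gamma,x)e(x)\in H_0 .
\]
\end{lemma}
\begin{proof}
The exponents of $m$ have sum zero, so they all vanish. The bundle of complete flags in $TM$ is a closed manifold and carries a stationary probability $\nu$ over $m$. The derivative of $g_n$ on this bundle preserves the vertical subbundle. On that subbundle, it and its inverse are bounded by a multiple of $\|D_xg_n\|\,\|(D_xg_n)^{-1}\|$. On the quotient it is $D_xg_n$. So all exponents of $\nu$ vanish, and $\nu$ is invariant by~\ref{F1}. Its conditional measures satisfy $\nu_{\gamma x}=A(\gamma,x)_*\nu_x$. By \ref{F2} and ergodicity they lie in one orbit $\GL_d(\R)/H$ with $H$ amenable. This is the first assertion.

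A Borel section of $\GL_d(\R)\to\GL_d(\R)/H$ gives linear frames $e_1(x)$ for which $e_1(\gamma x)^{-1}J(\gamma,x)e_1(x)$ lies in the preimage $H'$ of $H$ in $G_k$. The group $H'$ is amenable, because the kernel of $G_k\to\GL_d(\R)$ is nilpotent. By Lemma~\ref{orbit} we can write $e_1(x)^{-1}\sigma(x)=h(x)z_0$ with $h:\Omega\to H'$ measurable. Take $e=e_1h$, and let $H_0$ be the stabilizer of $z_0$ in $H'$.
\end{proof}

\paperpart{Regularity in measure}
\noindent\textbf{Outline of Part II.}
Lemma~\ref{blowup} shows that increments which are nearly additive and nearly equivariant have linear limits. Proposition~\ref{holder} applies it to the increments of an invariant structure. Proposition~\ref{affine} applies it to what remains after a nearly optimal linear term has been subtracted.

\section{Linear limits of increments}
In this part $r$ runs through the powers of $1/2$. Limits of functions are limits in measure, in the variables $\gamma$, $x\in\Omega$, and $v,w$ in bounded subsets of $\R^d$. The notation $o(r^a)$ has the same meaning. The values assigned to a function when $x+rv\notin\Omega$ play no role. We often use that $u(x+rv)\to u(x)$ for every measurable map $u$ into a separable metric space. Put
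\[
 v'=r^{-1}\bigl(\gamma(x+rv)-\gamma x\bigr)=A(\gamma,x)v+O(r).
\]
The change of variable $v\mapsto v'$ preserves Lebesgue measure. Let $\mathbf P$ be the product of $m$ and the uniform probability on the unit ball of $\R^d$. For $f:\Omega\times\R^d\to\R^N$ put
\[
 q(f)=\min\{t\ge0:\mathbf P(|f|\le t)\ge3/4\}.
\]

Let $B(\gamma,x)\in\GL_N(\R)$ and $C(\gamma,x)\in\Hom(\R^d,\R^N)$ be measurable. Call $(A,B)$ \emph{amenable} if there are an amenable Lie group $H$, continuous representations $\pi_1,\pi_2$ of $H$ on $\R^d,\R^N$, a measurable $c(\gamma,x)\in H$ and measurable invertible matrices $p_1(x),p_2(x)$ with
\[
 A=p_1(\gamma x)\pi_1(c)p_1(x)^{-1},\qquad B=p_2(\gamma x)\pi_2(c)p_2(x)^{-1}.
\]

\begin{lemma}[Linear limits]\label{blowup}
Let $(A,B)$ be amenable, let $r_j\to0$, and let $f_j:\Omega\times\R^d\to\R^N$ be measurable. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $f_j(x,v+w)-f_j(x,v)-f_j(x+r_jv,w)\to0$;
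\item $\bigl(f_j(\gamma x,v')-Bf_j(x,v)-Cv\bigr)/(1+|f_j(x,v)|)\to0$;
\item $q(f_j)\le1$.
\end{enumerate}
Then $f_j(x,v)\to L(x)v$ along a subsequence, where $L:\Omega\to\Hom(\R^d,\R^N)$ is measurable and $L(\gamma x)A=BL(x)+C$.
\end{lemma}
\begin{proof}
\textbf{Convergence of the graphs.}
Let $\mathcal Z$ be the set of Radon measures on $\R^d\times\R^N$ whose projection to $\R^d$ is at most Lebesgue measure. It is compact and metrizable in the vague topology. The group of matrices $T=\left(\begin{smallmatrix}A&0\\C&B\end{smallmatrix}\right)$ acts continuously on it by $T\nu=|\det A|\,T_*\nu$. Let $\nu_j(x)\in\mathcal Z$ be the image of Lebesgue measure under $v\mapsto(v,f_j(x,v))$.

For a compactly supported continuous $\psi$, condition (b) gives
\[
 \psi\bigl(v',f_j(\gamma x,v')\bigr)-\psi\bigl(Av,Bf_j(x,v)+Cv\bigr)\to0 .
\]
Indeed the two arguments are close where $f_j(x,v)$ is bounded, and both terms vanish where it is large. Integrating in $v$ gives $\dist(\nu_j(\gamma x),T(\gamma,x)\nu_j(x))\to0$. In the frames $p_1,p_2$, the matrices $T(\gamma,x)$ come from the amenable Lie group $H\ltimes\Hom(\R^d,\R^N)$. By Lemma~\ref{compact} we may assume that $\nu_j(x)\to\nu(x)$. The limit satisfies $\nu(\gamma x)=T(\gamma,x)\nu(x)$.

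\step{Moving the center.}
Write $\nu-u$ for the translate of $\nu$ by $-u$. By (a), the distance between $\nu_j(x+r_jv)$ and $\nu_j(x)-(v,f_j(x,v))$ tends to zero. Since $\nu_j\to\nu$ in measure, we also have
\begin{equation}\label{displaced}
 \nu_j(x+r_jv)\to\nu(x).
\end{equation}
Hence, for compactly supported continuous $\psi\ge0$,
\[
 \int_\Omega\int\psi(u)\dist\bigl(\nu_j(x)-u,\nu(x)\bigr)\,d\nu_j(x)(u)\,dm(x)\to0 .
\]
The inner integral is a bounded continuous function of $\nu_j(x)$. In the limit we find that, for almost every $x$, the measure $\nu(x)$ is invariant under translation by each point of its support. So $\nu(x)$ is zero or is a Haar measure on a closed subgroup $S_x$ of $\R^d\times\R^N$.

In the second case $S_x$ meets $\{0\}\times\R^N$ trivially, since otherwise the mass over a ball would be infinite. Its projection to $\R^d$ is a subgroup of positive Lebesgue measure, hence all of $\R^d$. Thus $S_x$ is the graph of a linear map $L(x)$. In both cases the projection of $\nu(x)$ is $a(x)$ times Lebesgue measure. The function $a$ is invariant, hence constant, and (c) gives $a\ge3/4$. The equation for $L$ follows from the equivariance of $\nu$.

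\step{No mass is lost.}
Fix $\eps>0$ and consider the inequalities
\[
 \begin{gathered}
 |f_j(x,v+w)-L(x)(v+w)|<\eps,\qquad |f_j(x+r_jv,w)-L(x)w|<\eps,\\
 |f_j(x,v+w)-f_j(x,v)-f_j(x+r_jv,w)|<\eps .
 \end{gathered}
\]
Outside a set of $(x,v)$ whose measure tends to zero, each of them holds for more than two thirds of the $w$ in the unit ball. For the first two this follows from $\nu_j(x)\to\nu(x)$, from \eqref{displaced} and from $a\ge3/4$. For the third it follows from (a). Some $w$ satisfies all three, and then $|f_j(x,v)-L(x)v|<3\eps$.
\end{proof}

\section{Constant and affine approximation}\label{sec:approximation}
Assume that $\lambda(\mu)=0$. Let $\sigma$ be an invariant structure of type $Z$, and put $N=\dim Z$. Partition $Z$ into countably many Borel pieces, and attach to each piece a chart that contains it. Let $s(x)\in\R^N$ be the coordinates of $\sigma(x)$ in the chart of its piece, and put
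\[
 \Delta_r(x,v)=s(x+rv)-s(x).
\]
Read the map $(y,z)\mapsto J(\gamma,y)z$ in the charts attached to $\sigma(x)$ and $\sigma(\gamma x)$. Let $C(\gamma,x)$ and $B(\gamma,x)$ be its derivatives in $y$ and in $z$ at $(x,s(x))$. By Lemma~\ref{reduction} the pair $(A,B)$ is amenable: the group $H_0$ acts on $\R^d$ through its linear part, and on $T_{z_0}Z$.

Outside a set whose measure tends to zero, $\sigma(x+rv)$ lies in the piece of $\sigma(x)$ and $\sigma(\gamma(x+rv))$ lies in the piece of $\sigma(\gamma x)$. Also $\Delta_r\to0$. Taylor's formula applied to \eqref{invariance} gives
\begin{equation}\label{taylor}
 \Delta_r(\gamma x,v')=B\Delta_r(x,v)+rCv+O\bigl(r^2+|\Delta_r(x,v)|^2\bigr),
\end{equation}
where the implied factor is bounded in measure.

\begin{proposition}[Approximation by constants]\label{holder}
$\Delta_r=o(r^\alpha)$ for every $\alpha<1$.
\end{proposition}
\begin{proof}
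Fix $\alpha\in(0,1)$ and put $\eta(r)=\max(q(\Delta_r),r^\alpha)$. For any sequence $r_j\to0$, the functions $f_j=\Delta_{r_j}/\eta(r_j)$ satisfy (a) and (c) of Lemma~\ref{blowup}. By \eqref{taylor} they satisfy (b) with $0$ in place of $C$. So $f_j\to L(x)v$ along a subsequence, and $\mathbf P(|L(x)v|\le1)\ge3/4$.

For $t>1$ this gives the strict inequality $\mathbf P(|L(x)v|<t)>3/4$. Indeed, for each $x$, either $|L(x)v|\le1$ on the whole unit ball, or $1<|L(x)v|<t$ on a nonempty open part of it. Since
\[
 \Delta_{r_j/2}(x,v)/\eta(r_j)=f_j(x,v/2)\to L(x)v/2,
\]
we conclude that $\limsup_{r\to0}q(\Delta_{r/2})/\eta(r)\le1/2$. Hence $\eta(r/2)\le2^{-\alpha}\eta(r)$ for small $r$, and $\eta(r)=O(r^\alpha)$. Every sequence $\Delta_{r_j}/\eta(r_j)$ has a convergent subsequence, so $\Delta_r=o(r^{\alpha'})$ for all $\alpha'<\alpha$.
\end{proof}

\begin{proposition}[Approximation by affine maps]\label{affine}
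There are measurable maps $\tau_r:\Omega\to\Hom(\R^d,\R^N)$ with
\[
 \Delta_r(x,v)-r\tau_r(x)v=o(r^{4/3}),\qquad \tau_r=o(r^{-1/5}).
\]
\end{proposition}
\begin{proof}
\textbf{Candidates for the derivative.}
Let $\mathcal V$ and $\mathcal T$ be the sets of measurable solutions of
\[
 L(\gamma x)A=BL(x)\qquad\text{and}\qquad \tau(\gamma x)A=B\tau(x)+C,
\]
respectively. The pointwise rank of a finite family in $\mathcal V$ is invariant, hence constant. The coefficients of a minimal pointwise linear relation, with one of them normalized to $1$, are constant for the same reason. So $\dim\mathcal V\le dN$, and a nonzero element of $\mathcal V$ is nonzero almost everywhere. The set $\mathcal T$ is empty or is a translate of $\mathcal V$.

The pairs $(\sigma,L)$ and $(\sigma,\tau)$ are invariant structures with fiber $\{(z,\ell):\ell\in\Hom(\R^d,T_zZ)\}$. The action is the tensorial action of $G_k$ in the first case, and the action of $G_{k+1}$ on $1$-jets of sections in the second. Proposition~\ref{holder} applies to them. Thus
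\begin{equation}\label{tauholder}
 \tau(x+rv)-\tau(x)=o(r^{9/10})\qquad\text{for each }\tau\in\mathcal V\cup\mathcal T .
\end{equation}

\step{The remainders.}
Let $\mathcal A$ be $\mathcal V$, or $\mathcal T$ if it is nonempty. Put
\[
 R_{r,\tau}(x,v)=\Delta_r(x,v)-r\tau(x)v,\qquad \eta_{\mathcal A}(r)=\inf_{\tau\in\mathcal A}q(R_{r,\tau}).
\]
By Proposition~\ref{holder}, $\eta_{\mathcal A}(r)=o(r^{9/10})$. Suppose that $r_j\to0$, $\tau_j\in\mathcal A$ and
\[
 q(R_{r_j,\tau_j})\le t_j,\qquad r_j^{3/2}\le t_j\le r_j^{9/10},
\]
and put $f_j=R_{r_j,\tau_j}/t_j$.

Fix a norm on the finite-dimensional span of $\mathcal A$. We claim that $\|\tau_j\|=O(r_j^{-1/10})$. If not, then along a subsequence $r_j^{1/10}\|\tau_j\|\to\infty$ and $\tau_j/\|\tau_j\|$ tends to a nonzero $L\in\mathcal V$. The functions $R_{r_j,\tau_j}/(r_j\|\tau_j\|)$ tend to $-L(x)v$, which is nonzero almost everywhere, while their $q$-values tend to zero. This is impossible.

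The defect of $R_{r,\tau}$ in condition (a) is $r(\tau(x+rv)-\tau(x))w$. By the claim and by \eqref{tauholder}, applied to a basis of the span, it is $o(r_j^{9/5})$ for our sequence. So $f_j$ satisfies (a) and (c). From \eqref{taylor}, Proposition~\ref{holder} and $v'=Av+O(r)$ we get
\[
 R_{r_j,\tau_j}(\gamma x,v')=BR_{r_j,\tau_j}(x,v)+r_j\bigl(B\tau_j(x)+C-\tau_j(\gamma x)A\bigr)v+o(r_j^{9/5}).
\]
Consequently
\begin{equation}\label{defect}
 f_j(\gamma x,v')-Bf_j(x,v)=
 \begin{cases}(r_j/t_j)\,Cv+o(1)&\text{if }\mathcal A=\mathcal V,\\ o(1)&\text{if }\mathcal A=\mathcal T.\end{cases}
\end{equation}
Suppose that the right side tends to zero. Lemma~\ref{blowup} then gives $f_j\to L(x)v$ along a subsequence, with $L\in\mathcal V$. The element $\tau_j+t_jL/r_j$ of $\mathcal A$ has remainder $t_j(f_j-Lv)$. Hence
\begin{equation}\label{improve}
 \eta_{\mathcal A}(r_j)/t_j\to0\quad\text{along a subsequence.}
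\end{equation}

\step{An invariant $1$-jet exists.}
Take $\mathcal A=\mathcal V$. If $\eta_{\mathcal V}(r_j)/r_j\to\infty$ for some sequence, the choice $t_j=2\eta_{\mathcal V}(r_j)$ contradicts \eqref{improve}. So $\eta_{\mathcal V}(r)<Kr$ for some $K$ and all small $r$. Now choose $t_j=Kr_j$. By \eqref{defect}, Lemma~\ref{blowup} applies with $C/K$ in place of $C$. Its limit $L$ satisfies $KL\in\mathcal T$.

\step{The estimate.}
Take $\mathcal A=\mathcal T$. If $\eta_{\mathcal T}(r_j)\ge r_j^{3/2}$ for some sequence, the choice $t_j=2\eta_{\mathcal T}(r_j)$ again contradicts \eqref{improve}. So for small $r$ there is $\tau_r\in\mathcal T$ with $q(R_{r,\tau_r})\le r^{3/2}$. By Lemma~\ref{blowup}, every sequence of the functions $r^{-3/2}R_{r,\tau_r}$ has a convergent subsequence. Thus $R_{r,\tau_r}=o(r^{4/3})$. The bound $\|\tau_r\|=O(r^{-1/10})$ gives the second assertion.
\end{proof}

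\paperpart{Regularity on an open set}
\noindent\textbf{Outline of Part III.}
The hypothesis $\lambda(\mu)=0$ concerns almost every point. Proposition~\ref{slow} turns it into an estimate at every point of an open set, by repeatedly doubling the time. Proposition~\ref{C1} uses this estimate to move the approximations of Part~II onto every small ball. The theorems are proved in Section~\ref{sec:proofs}.

\section{Slow growth from every point}
Assume that $\lambda(\mu)=0$, and replace $\mu$ by $\frac12(\mu+\delta_{\mathrm{id}})$. This preserves the group, the gap and the vanishing of the exponent. By \eqref{gap} and the parallelogram law, the operator $P\varphi=\int\varphi\circ\gamma\,d\mu$ now has norm at most $e^{-\kappa}$ on $L^2_0(m)$, for some $\kappa>0$. The same holds for its adjoint. So if $z$ is uniform in a small ball of radius $\rho$, and independent of the walk, then
\begin{equation}\label{mixing}
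 \|\operatorname{law}(g_tz)-m\|\le c\,\rho^{-d/2}e^{-\kappa t}
\end{equation}
in total variation. In this part $c$ denotes constants that may change from line to line.

Use a Riemannian metric with volume $m$. Then $\|D_x\gamma\|\ge1$ and $\|(D_x\gamma)^{-1}\|\le\|D_x\gamma\|^{d-1}$. Define the event
\[
 \cE(y,n,\delta)=\{\|D_yg_i\|<e^{\delta n}\text{ for }0\le i\le n\}.
\]

\begin{lemma}[Distortion]\label{distortion}
There are constants $K_k$ depending only on $k$ and $d$ with the following property. Let $\delta>0$, and let $n$ be large in terms of $\delta$ and $k$. On $\cE(y,n,\delta)$, every $z$ with $\dist(z,y)\le e^{-3d\delta n}$ satisfies
\[
 \|D_{g_lz}(g_ig_l^{-1})\|\le2e^{d\delta n}\qquad(0\le l\le i\le n),
\]
and the derivatives of $g_n$ at $z$ of order at most $k$, in a fixed finite atlas, are at most $e^{K_k\delta n}$.
\end{lemma}
\begin{proof}
Put $\Lambda=e^{d\delta n}$. For $z=y$ the displayed norms are at most $\Lambda$. Assume that the bound $2\Lambda$ holds on the ball for indices smaller than $i$. Then the orbits of $y$ and $z$ stay within $c\Lambda^{-2}$ up to time $i$. After parallel transport, their one-step derivatives differ by at most $c\Lambda^{-2}$. Expanding the product along the orbit of $z$ bounds it by $\Lambda(1+c\Lambda^{-1})^n\le2\Lambda$. This proves the first assertion.

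By the chain rule, $D^kg_{i+1}$ equals $D\gamma_{i+1}\,D^kg_i$ plus a polynomial with bounded coefficients in the lower derivatives of $g_i$. So $D^kg_n$ is a sum of $n$ such polynomials, each multiplied by a derivative that was just estimated. Induction on $k$ gives the second assertion.
\end{proof}

\begin{lemma}[Slow growth on average]\label{average}
For each $\delta>0$ there is $c_\delta$ such that $\int\bigl(1-\PP(\cE(x,n,\delta))\bigr)\,dm(x)\le c_\delta/n$.
\end{lemma}
\begin{proof}
Choose an integer $b$ with $\EE\int\log\|D_xg_b\|\,dm\le\delta b/2$. Let $x$ have law $m$, and put
\[
 \xi_l=\log\|D_{g_{lb}x}(g_{(l+1)b}\,g_{lb}^{-1})\|.
\]
This sequence is stationary, bounded and nonnegative. The Markov property and the bound on $P$ show that its covariances decay exponentially. For $i\le n$ we have $\log\|D_xg_i\|\le\sum_{l<\lfloor n/b\rfloor}\xi_l+cb$. The sum has mean at most $\delta n/2$ and variance $O(n)$. Apply Chebyshev's inequality.
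\end{proof}

\begin{proposition}[Slow growth on an open set]\label{slow}
There is a nonempty open set $U\subset M$ such that, for every $\delta>0$ and all sufficiently large $n$,
\[
 \PP(\cE(y,n,\delta))\ge1/2\qquad\text{for all }y\in U .
\]
\end{proposition}
\begin{proof}
\textbf{Extending the time.}
Put $\delta_0=\kappa/(4d^2)$. We claim that for each integer $a\ge2$ there is $c_a$ with
\begin{equation}\label{extend}
 \PP\bigl(\cE(y,t,\delta_0)\setminus\cE(y,at,2\delta_0/a)\bigr)\le c_a/t\qquad(y\in M,\ t\ge1).
\end{equation}
We may assume that $t$ is large. Put $\rho=e^{-\kappa t/d}=e^{-4d\delta_0t}$ and $\delta_1=\delta_0/(2da)$. Choose an auxiliary point $z$ uniformly in $B(y,\rho)$. The later walk $(g_{t+i}g_t^{-1})_{i\ge0}$ is independent of $g_tz$. By \eqref{mixing} and Lemma~\ref{average}, it satisfies $\cE(g_tz,at,\delta_1)$ except with probability $O(1/t)$.

Suppose that this event and $\cE(y,t,\delta_0)$ both occur. Lemma~\ref{distortion} for the first $t$ steps gives
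\[
 \dist(g_ty,g_tz)\le2e^{-3d\delta_0t}\le e^{-3d\delta_1at}.
\]
So Lemma~\ref{distortion} applies to the later walk, with center $g_tz$, at the point $g_ty$. For $0\le i\le at$ we obtain
\[
 \|D_yg_{t+i}\|\le2e^{d\delta_1at}\,e^{\delta_0t}=2e^{3\delta_0t/2}<e^{2\delta_0t}.
\]
This proves \eqref{extend}.

\step{The open set.}
By Lemma~\ref{average} there is $t_0>20c_2$ for which
\[
 U=\{y\in M:\PP(\cE(y,t_0,\delta_0))>9/10\}
\]
is nonempty. This set is open by Fatou's lemma. Sum \eqref{extend} with $a=2$ over the times $2^jt_0$. We get $\PP(\cE(y,2^jt_0,\delta_0))\ge4/5$ for all $y\in U$ and $j\ge0$.

Given $\delta$, fix an integer $a\ge\max(2,4\delta_0/\delta)$. For large $n$ choose $t=2^jt_0$ with $n\le at<2n$. Then $\cE(y,at,2\delta_0/a)\subset\cE(y,n,\delta)$. By \eqref{extend} the first event has probability at least $4/5-c_a/t$.
\end{proof}

\section{Transport of the approximations}
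Shrink $U$ to a ball with compact closure in $\Omega$. It does not depend on any structure.

\begin{proposition}[Differentiability]\label{C1}
Every invariant structure $\sigma$ agrees almost everywhere on $U$ with a $C^1$ structure.
\end{proposition}
\begin{proof}
\textbf{The target.}
By Lemma~\ref{reduction}, $\sigma$ takes its values in one $G_k$-orbit. An orbit is an injectively immersed homogeneous space, so we may assume that $Z$ is the quotient of $G_k$ by a closed subgroup. A right-invariant Riemannian metric on $G_k$ descends to a complete metric on $Z$. For this metric the map $z\mapsto uz$ is $\|\Ad u\|$-Lipschitz, and the map $u\mapsto uz$ is $1$-Lipschitz.

Put $\theta=4^{-d-1}$. Below, $K$ denotes constants depending only on $k$ and $d$. We fix $\eps>0$ small in terms of these, and then let $\rho\to0$. Let $r$ be a power of $1/2$ with $\rho^{1-2\eps}\le r<2\rho^{1-2\eps}$. We run the next two steps twice. The first time we use Proposition~\ref{holder}, with $\beta=1/2$ and $\tau_r=0$. The second time we use Proposition~\ref{affine}, with $\beta=4/3$.

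\step{A large set with a good approximation.}
Choose a compact $\Omega_0\subset\Omega$, and a finite union $Z_0$ of compact subsets of the pieces of $Z$, such that $X_0=\Omega_0\cap\sigma^{-1}Z_0$ has measure greater than $1-\theta/10$. Tile $\R^d$ by cubes $Q$ of diameter $r$. Choose $x$ with law $m$, and $x'$ uniformly in the cube of $x$. The law of $(x,(x'-x)/r)$ is at most a fixed multiple of $\mathbf P$. So with probability at least $1-\theta/5-o(1)$, both points lie in $X_0$, their $\sigma$-values lie in the same piece, and
\[
 |\tau_r(x)|\le r^{-1/5},\qquad |s(x')-s(x)-\tau_r(x)(x'-x)|\le r^\beta .
\]
By Fubini's theorem we can fix the point $x$ in each cube. We obtain a set $Y\subset\Omega_0$ and, for each cube $Q$ meeting $Y$, a map $\ell_Q:Q\to Z$ such that
\begin{equation}\label{cube}
 \dist(\sigma,\ell_Q)\le cr^\beta\quad\text{on }Y\cap Q .
\end{equation}
The map $\ell_Q$ takes a value $z_Q\in Z_0$. In the chart attached to $z_Q$ it is affine with slope at most $r^{-1/5}$, and it is constant when $\tau_r=0$. Remove from $Y$ the points within $2\rho^{1-\eps}$ of the boundary of their cube. For small $\rho$ we still have $m(Y)\ge1-\theta/4$.

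\step{Moving a ball into this set.}
Let $y$ be any point of $U$, and put $n=\lceil(d/\kappa)\log(1/\rho)\rceil$. Choose $\delta$ small in terms of $\eps$ and $k$. By Lemma~\ref{distortion}, on $\cE(y,n,\delta)$ the derivatives of $g_n$ of order at most $k+2$ are bounded by $\rho^{-\eps/2}$ on $B(y,\rho)$. By Proposition~\ref{slow} this event has probability at least $1/2$. By \eqref{mixing}, the expected fraction of $B(y,\rho)$ that $g_n$ maps outside $Y$ is at most $\theta/3$. Hence there is $g\in\Gamma$ that satisfies the derivative bounds and maps all but a fraction $\theta$ of $B(y,\rho)$ into $Y$. The image of the ball has diameter less than $2\rho^{1-\eps}$, so it lies in one cube $Q$.

For $x\in B(y,\rho)$ put
\[
 I(x)=J(g,x)^{-1},\qquad h(x)=I(x)\,\ell_Q(gx).
\]
View $G_k$ as a matrix group through its action on $k$-jets of functions. Since $|\det Dg|=1$, the entries of $I^{\pm1}$ are polynomials in the derivatives of $g$ of order at most $k$. So these entries, their first two derivatives and $\|\Ad I\|$ are at most $\rho^{-K\eps}$. In particular $I(x)I(y)^{-1}$ is within $\rho^{1-K\eps}$ of the identity. Invariance gives $\sigma(x)=I(x)\sigma(gx)$ almost everywhere. With \eqref{cube} we conclude that
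\begin{equation}\label{ball}
 \dist(\sigma,h)\le\rho^{\beta-K\eps}\quad\text{on all but a fraction $\theta$ of }B(y,\rho).
\end{equation}
How small $\rho$ must be does not depend on $y\in U$.

\step{Continuity.}
In the first run $\ell_Q$ is constant, so $h$ varies by at most $\rho^{1-K\eps}$. Thus there is a point $z_{y,\rho}\in Z$ that is within $\rho^{1/3}$ of $\sigma$ on all but a fraction $\theta$ of $B(y,\rho)$. Let $y,y'\in U$ with $|y-y'|\le\rho$. The exceptional sets for $B(y',\rho)$ and $B(y,2\rho)$ together cover less than half of $B(y',\rho)$. Therefore
\[
 \dist(z_{y',\rho},z_{y,2\rho})\le3\rho^{1/3}.
\]
It follows that $z_{y,2^{-i}}$ converges to a H\"older function of $y$. This function equals $\sigma$ at the points of approximate continuity of $\sigma$. We may now assume that $\sigma$ is continuous on $U$.

\step{The first derivative.}
Let $y$ vary in a small ball that $\sigma$ maps into a compact subset of one chart of $Z$. In the second run write $\ell_Q(x)=\exp(\zeta(x))z_Q$, where $\zeta$ takes small values in the orthogonal complement of the isotropy algebra of $z_Q$. Since $Z_0$ is compact,
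\[
 |\zeta|\le cr^{4/5},\qquad |D\zeta|\le cr^{-1/5},\qquad |D^2\zeta|\le cr^{-2/5}.
\]
We have
\[
 h(x)=u(x)\,I(y)z_Q,\qquad u(x)=I(x)I(y)^{-1}\exp\bigl(\Ad I(y)\,\zeta(gx)\bigr).
\]
As $\rho\to0$, the map $u$ tends uniformly to the identity. Its first and second derivatives are at most $\rho^{-1/5-K\eps}$ and $\rho^{-2/5-K\eps}$. By \eqref{ball} and the continuity of $\sigma$, the point $I(y)z_Q$ is close to $\sigma(y)$. Hence $h$ takes its values in the chosen chart, and there $|D^2h|\le\rho^{-2/5-K\eps}$.

Let $a_{y,\rho}$ be the affine Taylor polynomial of $h$ at $y$. By \eqref{ball}, $|\sigma-a_{y,\rho}|\le\rho^{5/4}$ on all but a fraction $\theta$ of $B(y,\rho)$. An affine map bounded by $t$ on half of a ball is bounded by $ct$ on the whole ball. So for $|y-y'|\le\rho$ the maps $a_{y',\rho}$ and $a_{y,2\rho}$ differ by at most $c\rho^{5/4}$ on $B(y',\rho)$, and their slopes differ by at most $c\rho^{1/4}$. Summing over dyadic $\rho$ gives affine limits $a_y$ with $a_y(y)=\sigma(y)$ and, for nearby $y,y'$,
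\[
 |\sigma(y')-a_y(y')|\le c|y'-y|^{5/4},\qquad \|Da_{y'}-Da_y\|\le c|y'-y|^{1/4}.
\]
Thus $\sigma$ is $C^1$.
\end{proof}

\section{Metrics and webs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{regularity}]
Put $O=\bigcup_{\gamma\in\Gamma}\gamma U$. This set is open and invariant, and it has full measure by ergodicity. By Proposition~\ref{C1} and invariance, every invariant structure has a $C^1$ representative on each $\gamma U$. These representatives agree on overlaps. The $1$-jet of the resulting structure on $O$ is again an invariant structure. Induction gives (1).

Apply (1) to the structure of type $\GL_d(\R)/H$ from Lemma~\ref{reduction}. It defines a smooth invariant principal $H$-subbundle $\mathcal F$ of the frame bundle of $O$. Let $H_1<H$ be the subgroup of finite index given by~\ref{F3}. The covering $\widetilde O=\mathcal F/H_1$ has property (2).

Conversely, assume (2) and let $\mu$ be symmetric. Lift $m$ and the reference metric to $\widetilde O$, and fix one of the finitely many ergodic components. Let $b_i(\gamma,x)$ be the logarithm of the Jacobian of $\gamma$ on $E_i/E_{i-1}$. It is bounded for $\gamma$ in the support of $\mu$, and $b_i(\gamma^{-1},\gamma x)=-b_i(\gamma,x)$. So its mean is zero, and the exponents on $E_i/E_{i-1}$ have sum zero. The conformal structure bounds the logarithm of the ratio of the extreme singular values of $D_xg_n$ on this quotient by $u(x)+u(g_nx)$, for a finite measurable function $u$. Since $u(g_nx)/n\to0$ in measure, these exponents are equal. Hence all exponents vanish.
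\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric}]
An invariant measurable metric gives $\log\|D_xg_n\|\le u(x)+u(g_nx)$ with $u$ finite and measurable. So $\lambda(\mu)=0$. By Theorem~\ref{regularity} the metric is smooth on $O$. We use its path distance, which is infinite between different components of $O$.

Let $R(x)\in(0,\infty]$ be the supremum of the radii of the compact closed balls about $x\in O$. This function is continuous and invariant, hence constant. Every Cauchy sequence therefore eventually lies in a compact ball, and $O$ is complete. By ergodicity the Riemannian volume is a constant multiple of $m$, and the volume of the unit ball about $x$ equals a positive constant on a set $O_1$ of full measure. So a maximal $2$-separated subset of $O_1$ is finite. The closed balls of radius $2$ about its points are compact and cover $O_1$, hence they cover $O$. Thus $O$ is compact, and $O=M$ because $M$ is connected.

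The closure of $\Gamma$ in the isometry group is a compact Lie group. The distance to one of its orbits is a continuous invariant function. It vanishes identically by ergodicity, so the action of this group is transitive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\lambda(\mu)=0$, and put $E=E_1$ in Theorem~\ref{regularity}. Let $E^{(j)}$ be spanned by the brackets of length at most $j$ of sections of $E$. The ranks of $E^{(1)},\ldots,E^{(d+1)}$ are lower semicontinuous, so they are locally constant outside a closed nowhere dense invariant subset of $\widetilde O$. Remove its projection from $O$. The remaining open set still has full measure by ergodicity, and $E^{(d)}$ is involutive over it.

The part of $\widetilde O$ on which $E^{(d)}\ne T\widetilde O$ is open, closed and invariant. Its number of sheets over a point of $O$ is locally constant and invariant, hence constant. If this part is nonempty, it carries an invariant web. It remains to treat the case in which $E$ is bracket generating on $\widetilde O$.

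An inner product on $E_x$ induces one on each $E^{(j)}_x/E^{(j-1)}_x$, because the iterated bracket presents this space as a quotient of $E_x^{\otimes j}$. It therefore induces a density on $T_x\widetilde O$. Scaling the inner product multiplies the density by a positive power of the scale. So the invariant conformal class on $E$ contains a unique metric whose density is the lift of $m$. This metric is smooth and invariant. Let $\nabla^E$ be its gradient along $E$. The operator $\mathcal L=\operatorname{div}_m\nabla^E$ commutes with $\Gamma$ and satisfies H\"ormander's condition. The subelliptic estimates of~\cite{Hormander} and the Sobolev inequality give an integer $p$ such that
\[
 |d_x\varphi|\le c_x\,\|\varphi\|_*,\qquad \|\varphi\|_*=\max_{0\le i\le p}\sup|\mathcal L^i\varphi|
 \qquad(\varphi\in C_c^\infty(\widetilde O)).
\]
Hence $|v|_x=\sup\{|d_x\varphi(v)|:\|\varphi\|_*\le1\}$ is a norm on $T_x\widetilde O$. It is invariant and lower semicontinuous in $x$. Take the maximum of these norms over the sheets, and then the inner product whose unit ball is the John ellipsoid of the resulting unit ball. This is an invariant measurable Riemannian metric on $M$. By Theorem~\ref{metric} it is smooth.
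\end{proof}

\begin{proof}[Proof of Corollary~\ref{spheres}]
Suppose that $\lambda(\mu)=0$. Since all orbits are dense, an invariant web would be defined on all of $S^d$. The sphere is simply connected, so the web would give a nonzero proper subbundle of $TS^d$. This is impossible, because the Euler class is nonzero and the cohomology vanishes in degrees $1,\ldots,d-1$. By Theorems~\ref{main} and~\ref{metric}, $\Gamma$ preserves a homogeneous metric. An effective transitive action of a compact connected Lie group on an even-dimensional sphere is equivalent to the linear action of $\mathrm{SO}(d+1)$, or of the exceptional group $\mathrm G_2$ when $d=6$~\cite{MS,Borel}. In both cases the isotropy representation is irreducible, so the metric is round.
\end{proof}

\end{document}
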